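\documentclass[10pt]{amsart}
\usepackage{amsmath, amsfonts, amsthm, amssymb, hyperref}

\title{An effective transverse invariant in Khovanov homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{theoremA}{Theorem~\ref{thm:main}}
\newtheorem*{theoremB}{Theorem~\ref{thm:effective}}
\newtheorem*{theoremC}{Theorem~\ref{thm:flype}}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Kh}{\widetilde{\mathrm{Kh}}}
\newcommand{\Braid}{\mathfrak{B}}
\newcommand{\s}{\sigma}
\newcommand{\slk}{\mathrm{sl}}
\newcommand{\col}{\mathrm{col}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\st}[1]{\lbrack #1\rbrack}
\newcommand{\g}[1]{\langle #1\rangle}

\begin{document}

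\begin{abstract}
To a transverse knot in the standard contact $3$--sphere we associate a class in its reduced Khovanov homology, in homological degree two. The class is an explicit sum over pairs of positive crossings of a braid representative. We prove that it is effective: there are infinitely many pairs of transverse knots with the same smooth type and self-linking number such that the class vanishes for one knot and not for the other. Unlike Plamenevskaya's class, it changes under negative flypes. We use this to show that a large class of negative flypes, on any number of strands, change the transverse type of a knot.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Plam}, Plamenevskaya found a distinguished cycle in the Khovanov complex \cite{K} of a closed braid, and proved that its homology class $\psi$ is an invariant of the corresponding transverse link in $(S^3,\xi_{st})$. A transverse invariant is called \emph{effective} if it separates some two transverse knots with the same smooth type and self-linking number. The invariants later found in knot Floer homology \cite{OST, NOT} and in knot contact homology \cite{Ng} are effective. It is not known whether $\psi$ is.

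There have been many attempts to get more out of Khovanov's theory. Variants and refinements of $\psi$ were constructed by Wu \cite{Wu}, Lipshitz-Ng-Sarkar \cite{LNS}, Collari \cite{Collari} and Montes de Oca \cite{MdO}. Lipshitz-Ng-Sarkar also identified an obstacle: $\psi$ and its filtered refinement are unchanged by \emph{negative flypes}, which are the main source of transversely non-simple knots.

A second line of attack uses the annular filtration. The invariant $\kappa$ of Hubbard-Saltz \cite{HS} separates some braids related by a negative flype, but it is not a transverse invariant. Grigsby-Licata-Wehrli \cite{GLW} extracted transverse invariants from their annular Rasmussen invariants $d_t$, and showed that these are ineffective. To our knowledge, no transverse invariant defined from Khovanov homology has been shown to be effective (cf.\ \cite{HL, Zhang}).

The constructions above all start from $\psi$, or a deformation of it, in homological degree zero. We look in degree two instead. Given a braid word $\beta$, set
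\[\varphi(\beta) := \sum [c,c'].\]
The sum is over all pairs consisting of a positive letter $c=\s_i$ and a later positive letter $c'$ equal to $\s_i$ or $\s_{i-1}$. In the generator $[c,c']$, every crossing other than $c,c'$ has its braid-like resolution. All circles are labeled $v_-$, except that when $c'=\s_i$ the circle between $c$ and $c'$ is labeled $v_+$. Write $\Kh$ for reduced Khovanov homology over $\Z$, and $\slk$ for the self-linking number.

\begin{theoremA}
Let $T$ be a transverse knot, represented by a braid word $\beta$. Then $\varphi(\beta)$ is a cycle, and its class $\varphi(T)\in\Kh^{2,\,\slk(T)+5}(T)$ has the following properties.
\begin{enumerate}
\item Up to sign, $\varphi(T)$ is an invariant of the transverse isotopy class of $T$.
\item It is preserved by the cobordism maps that delete a positive crossing or insert a negative one.
\item It vanishes if $T$ is a stabilization, or if some braid representing $T$ is not right-veering.
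\end{enumerate}
\end{theoremA}

These properties are shared by $\psi$. The difference appears under flypes. Consider the braids of Khandhawit-Ng \cite{KhNg},
\begin{align*}
A_a &:= \s_3\s_2^{-2}\s_3^{2a+2}\s_2\s_3^{-1}\,\s_1^{-1}\s_2\s_1^{2},\\
B_a &:= \s_3\s_2^{-2}\s_3^{2a+2}\s_2\s_3^{-1}\,\s_1^{2}\s_2\s_1^{-1}.
\end{align*}
For each $a\geq 0$ they close to the same prime knot, with self-linking number $2a-1$. For $a=0$ this knot is the mirror of $10_{132}$, the last example studied in \cite{GLW}.

\begin{theoremB}
For every $a\geq 0$, the class $\varphi(\widehat{A}_a)$ is zero and the class $\varphi(\widehat{B}_a)$ has infinite order. In particular, $\varphi$ is an effective transverse invariant, and so is the property that $\varphi$ vanishes.
\end{theoremB}

These pairs were distinguished in \cite{NOT, KhNg} using knot Floer homology. What is new is that Khovanov homology distinguishes them. The proof is by hand.

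The class also carries information when it is nonzero on both knots. Call a knot $K$ \emph{rigid} if every diffeomorphism of $(S^3,K)$ preserving the orientations of both $S^3$ and $K$ is isotopic to the identity through such diffeomorphisms. For example, a hyperbolic knot is rigid if it has no symmetry other than possibly one strong inversion.

\begin{theoremC}
Let $n,k\geq 2$. Let $P,Q\in\Braid_n$ each have the form $\gamma\s_{n-1}\gamma'$ with $\gamma,\gamma'$ quasipositive (possibly trivial). If the braids
\[\s_n^{-1}P\s_n^{k}Q \qquad\text{and}\qquad \s_n^{k}P\s_n^{-1}Q\]
close to a rigid knot, then their closures are not transversely isotopic.
\end{theoremC}

For $n=2$, flypes of this shape gave Birman-Menasco their examples of transversely non-simple knots \cite{BM}. Like theirs, our proof ends by examining a link carried by the same flype. The use of naturality together with the symmetry group follows Ozsv\'ath-Stipsicz \cite{OS}. We emphasize that we do not decide whether $\psi$ itself is effective.

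The construction rests on a simple observation. Every closed braid is obtained from a positive torus link by deleting positive crossings, and by \cite[Thm.~4]{Plam} the resulting cobordism map sends the lowest class of the torus link to $\psi$. The class $\varphi$ is the image of the \emph{next} class in the stable homology of torus links (cf.\ \cite{GOR}). Its expression as a sum over pairs of crossings resembles the formulas for the operators of Gorsky-Hogancamp-Mellit \cite{GHM} and Sano \cite{Sano}, although we make no use of those operators.

\section{Algebraic Preliminaries}\label{sec:alg}

Let $V=\Z[x]/(x^2)$, with $1=v_+$ and $x=v_-$. A generator of the Khovanov complex is a complete resolution with each circle labeled $1$ or $x$. We write $S$ for any saddle map. It merges circles by multiplication, and splits them by
\[\Delta(1)=1\otimes x+x\otimes 1,\qquad \Delta(x)=x\otimes x.\]
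For a point $r$ of the diagram, $x_r$ denotes multiplication by $x$ on the circle through $r$. If $r,r'$ lie on the two arcs surgered by a saddle, then
\begin{equation}\label{eq:saddle}
Sx_r=Sx_{r'}=x_rS=x_{r'}S,\qquad SS=x_r+x_{r'},
\end{equation}
where $SS$ is the saddle followed by its reverse. The second identity gives the standard fact that $x_r$ is chain homotopic to $\pm x_{r'}$ when $r$ and $r'$ lie on the same link component.

\subsection{The complex of a braid word}
Braid words are drawn from bottom to top, and $c<c'$ means that the letter $c$ precedes the letter $c'$. The \emph{column} of $c=\s_i^{\pm1}$ is $\col(c)=i$. If $\beta\in\Braid_n$ has writhe $w$, then $\slk=w-n$. The \emph{cut} is the segment along which the top of $\beta$ is joined to the bottom in the closure $\widehat\beta$. A \emph{based word} is a braid word together with a choice $p$ of one of the $n$ points of $\widehat\beta$ on the cut.

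Each letter has a braid-like resolution $I$ and a cup-cap resolution $E$, which we write $E_i$ if the column is $i$. A positive letter contributes the complex $I\xrightarrow{S}E$ in degrees $0,1$. A negative letter contributes $E\xrightarrow{S}I$ in degrees $-1,0$. We use Koszul signs: \emph{the saddle at $c$ has sign $(-1)^m$, where $m$ is the number of letters preceding $c$ that are resolved by $E$.}

Let $(C(\beta),d)$ be the reduced complex, spanned by the generators in which the circle through $p$ is labeled $x$. Thus $x_p=0$ on $C(\beta)$. Its homology is $\Kh(\beta)$. A generator of homological degree $i$ has quantum degree
\[j=w+i+\#\{\text{labels }1\}-\#\{\text{labels }x\}+1.\]
Plamenevskaya's cycle $\psi(\beta)$ is the all-$I$ resolution with all labels $x$. It has bidegree $(0,\slk+1)$.

Let $\beta\setminus c$ be the word obtained by deleting $c$. There are chain maps
\[\pi_c:C(\beta)\to C(\beta\setminus c)\quad(c\text{ positive}),\qquad \iota_c:C(\beta\setminus c)\to C(\beta)\quad(c\text{ negative}),\]
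given by projection onto, and inclusion of, the generators in which $c$ is resolved by $I$.

\subsection{Twist regions}
We will need the usual small models for twist regions (cf.\ \cite[Sec.~6.2]{K}), with their signs. Let $x_{\rm bot}$ and $x_{\rm top}$ denote multiplication by $x$ on the bottom and top arcs of a cup-cap tangle.

\begin{lemma}\label{lem:twist}
\begin{enumerate}
\item In a block $\s_i^k$ with $k>0$, let $E^{(m)}$ be the sum of all ways of resolving exactly $m$ letters by $E$, with the circles between them labeled $1$. These span a subcomplex
\[I\xrightarrow{\ S\ }E^{(1)}\xrightarrow{x_{\rm bot}-x_{\rm top}}E^{(2)}\xrightarrow{x_{\rm bot}+x_{\rm top}}E^{(3)}\longrightarrow\cdots,\]
where $E^{(m)}=0$ for $m>k$. For $k\leq2$ its inclusion is a quasi-isomorphism.
\item The complex of a block $\s_i^{-2}$ has a quotient
\[E^{(2)}\xrightarrow{x_{\rm bot}-x_{\rm top}}E^{(1)}\xrightarrow{\ S\ }I,\]
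in which $E^{(m)}$ is a cup-cap tangle in degree $-m$. The quotient map is a quasi-isomorphism and is the identity on $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix $m+1\geq2$ letters resolved by $E$. Let $x_0,\dots,x_{m+1}$ act on the successive components of this resolution, from the bottom arc to the top arc. The coefficient of the resolution in $dE^{(m)}$ is
\[\sum_{l=1}^{m+1}(-1)^{l-1}(x_{l-1}+x_l)=x_0+(-1)^mx_{m+1}.\]
For $k=2$, the quotient consists of $EI$ mapping isomorphically to $EE$ with middle label $x$.

(2) With the middle label as a subscript, $d(EE_1)=IE-EI$ and $d(EE_x)=x_{\rm bot}IE-x_{\rm top}EI$. Divide by the acyclic subcomplex generated by $EE_1$.
\end{proof}

\section{Topological Preliminaries}\label{sec:top}

A \emph{based link} is an oriented link in $S^3$ with a point $p$ on it and a unit normal vector at $p$. A based word determines a based link, using the blackboard normal. Rotating $S^3$ to put the frame at $p$ in a standard position, and removing a small ball around $p$, turns a based link into a $(1,1)$--tangle.

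Khovanov \cite{KTangle} and Bar-Natan \cite{BN} proved that a tangle cobordism induces a map of tangle complexes which, up to sign and homotopy, depends only on its isotopy class rel boundary. Hence isotopies of based links, and band moves away from $p$, induce maps on $\Kh$ that are functorial up to sign. The point $p$ may slide along the link during such an isotopy.

The maps $\pi_c$ and $\iota_c$ are induced by band moves. Indeed, deleting a positive crossing is a saddle followed by the removal of a positive kink, and the induced map is $\pi_c$ by the counit axiom (cf.\ \cite[Thm.~4]{Plam}). The case of $\iota_c$ is dual.

\begin{definition}
The \emph{Markov moves} on based words are the following isotopies of based links, and their inverses.
\begin{enumerate}
\item[(M1)] Cancel a subword $\s_i^{\pm1}\s_i^{\mp1}$.
\item[(M2)] Apply $\s_i\s_{i+1}\s_i=\s_{i+1}\s_i\s_{i+1}$, or $\s_i\s_j=\s_j\s_i$ with $|i-j|\geq2$.
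\item[(M3)] Replace $\s_i\beta$ by $\beta\s_i$, sliding $p$ along its strand so that it stays on the cut.
\item[(M4)] Replace $\beta\in\Braid_n$ by $\beta\s_n\in\Braid_{n+1}$.
\end{enumerate}
\end{definition}

A negative letter can be moved across the cut by combining (M1) and (M3). Moving the whole word across the cut moves $p$ by the permutation of the braid. So if $\widehat\beta$ is a knot, any two choices of $p$ are related by Markov moves. Every transverse knot is transversely isotopic to a closed braid \cite{Benn}, and the transverse Markov theorem \cite{OrShev, Wrinkle} now takes the following form: \emph{two based words representing transversely isotopic knots are related by Markov moves.}

A Markov move commutes, up to isotopy of cobordisms, with the band move at any letter $c$ not involved in it. The induced isomorphism of $\Kh$ therefore commutes with $\pi_c$ or $\iota_c$ up to sign.

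The next lemma is used only for Theorem \ref{thm:flype}.

\begin{lemma}\label{lem:rigid}
Suppose the based word $\beta$ closes to a rigid knot $K$. Then every isotopy of based knots from $\widehat\beta$ to itself induces, up to sign, the same automorphism of $\Kh(\beta)$ as some sequence of Markov moves.
\end{lemma}

\begin{proof}
Extend the isotopy to an ambient isotopy $f_t$ with $f_0=\mathrm{id}$. The group of diffeomorphisms of $S^3$ fixing a frame at $p$ is contractible \cite{Hatcher}. So the resulting loop of $(1,1)$--tangles depends, up to homotopy, only on $f_1$. Since $K$ is rigid, we may therefore assume that each $f_t$ preserves $K$.

The isotopy is now a loop in the unit normal bundle of $K$. The fundamental group of this torus is generated by the blackboard longitudes of $\beta$ and $\beta\s_n$, since they differ by a meridian. Each of these two loops is realized by repeatedly moving letters across the cut.
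\end{proof}

\section{Proof of Main Theorem}\label{sec:main}

Let $c<c'$ be positive letters of a based word $\beta\in\Braid_n$. Resolve them by $E$ and all other letters by $I$. If their columns differ, there are $n-2$ circles, and $[c,c']$ denotes the generator with all labels $x$. If they lie in the same column $i$, there are $n$ circles. Two of these come from strands $i$ and $i+1$: an \emph{inner} circle between $c$ and $c'$, and an \emph{outer} circle meeting the cut. In this case $[c,c']$ has label $1$ on the inner circle and $x$ on all the others.

\begin{definition}
$\varphi(\beta):=\sum[c,c']$, summed over the pairs of positive letters $c<c'$ with $\col(c)-\col(c')\in\{0,1\}$.
\end{definition}

Every circle meeting the cut is labeled $x$, so $\varphi(\beta)\in C(\beta)$. Its bidegree is $(2,\slk+5)$. It lies in annular grading $-n+2$, one step above $\psi$. Directly from the definition,
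\begin{equation}\label{eq:natural}
\pi_c\,\varphi(\beta)=\varphi(\beta\setminus c),\qquad \iota_c\,\varphi(\beta\setminus c)=\varphi(\beta).
\end{equation}

\begin{lemma}\label{lem:cycle}
$\varphi(\beta)$ is a cycle.
\end{lemma}

\begin{proof}
Consider the component of $d\varphi$ at the resolution in which three positive letters $c_1<c_2<c_3$ are resolved by $E$. The pairs $(c_2,c_3)$, $(c_1,c_3)$, $(c_1,c_2)$ contribute with signs $+,-,+$.

If the three columns are distinct, each saddle merges two circles labeled $x$ and gives zero. If the columns are all equal, the labels on the two circles between the letters sum to
\[x\otimes1-(x\otimes1+1\otimes x)+1\otimes x=0.\]

Suppose two letters lie in column $i$ and one in column $j\neq i$. A pair in different columns that occurs in $\varphi$ maps by a split to the all-$x$ generator. The pair in column $i$ maps by a merge. This gives the all-$x$ generator if the third letter touches the inner circle, and zero otherwise. For the column patterns $(i,i,j)$ and $(j,i,i)$, the merge gives zero, and the other two pairs either both occur and cancel or are both absent. For the pattern $(i,j,i)$ with $|i-j|\geq2$, nothing contributes. For $(i,j,i)$ with $|i-j|=1$, exactly one of $(c_1,c_2)$ and $(c_2,c_3)$ occurs in $\varphi$, and it cancels the contribution of $(c_1,c_3)$.
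\end{proof}

From now on we use the same symbols for the cycles $\varphi,\psi$ and for their homology classes.

We next show that $\varphi$ generates its homology group when $\beta$ is sufficiently positive. The second Khovanov homology of positive braid links has been studied before (see \cite{KMMS}), but we need to identify a generator, so we give a direct argument. It uses the chromatic complex of Helme-Guizon-Rong \cite{HR} and its comparison with the Khovanov complex (cf.\ \cite{HPR}).

Let $\beta$ be a positive word and $z$ a chain of bidegree $(2,\slk+5)$. For letters $c<f$ in different columns, the only generator of this bidegree at their resolution is $[c,f]$. Let $a_{cf}$ be its coefficient in $z$. For $c<c'$ in the same column, the generators have exactly one label $1$. Let $b_{cc'}(Z)$ be the coefficient of the one with label $1$ on the circle $Z$, with $b_{cc'}(Z)=0$ if $p\in Z$. Write $b^{\rm in}_{cc'}$ and $b^{\rm out}_{cc'}$ for the values on the inner and outer circles, and set
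\[\lambda_{cc'}(z):=b^{\rm in}_{cc'}-b^{\rm out}_{cc'}.\]
Note that $\lambda_{cc'}(\varphi(\beta))=1$.

\begin{proposition}\label{prop:positive}
Let $\beta\in\Braid_n$ be a positive based word with a letter in every column.
\begin{enumerate}
\item $\Kh^{2,\slk+3}(\beta)=0$.
\item A cycle of bidegree $(2,\slk+5)$ is a boundary if and only if every $\lambda_{cc'}$ vanishes on it.
\item If $n\geq2$ and $\beta$ contains the subword $(\s_1\cdots\s_{n-1})^2$, then $\Kh^{2,\slk+5}(\beta)$ is infinite cyclic, generated by $\varphi(\beta)$.
\end{enumerate}
\end{proposition}

\begin{proof}
A set $J$ of letters defines a graph on the vertices $1,\dots,n$, with an edge from $i$ to $i+1$ for each letter of $J$ in column $i$. Let $\cK_J$ be spanned by the labelings of its components by $1$ or $x$ in which the component of the marked strand has label $x$. Make $\cK=\bigoplus_J\cK_J$ a complex, graded by $|J|$, as follows. Adding an edge acts by multiplication if it joins two components, and by the identity otherwise, with Koszul signs.

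We claim that $\cK$ has homology only in degree $0$. This is clear for $n=1$. For $n\geq 2$, one of the vertices $1,n$ is unmarked, say $n$. Let column $n-1$ contain $k\geq1$ letters, and let $\cK'$ be the complex obtained by deleting this column and the vertex $n$. Filter $\cK$ by the number of letters of $J$ outside column $n-1$. The associated graded complex is a sum of complexes
\[\cK'_{J'}\otimes V\to\cK'_{J'}\otimes\Z^k\to\cK'_{J'}\otimes\Lambda^2\Z^k\to\cdots.\]
Each is the augmented cochain complex of a simplex, with its first map precomposed with the surjective multiplication $\cK'_{J'}\otimes V\to\cK'_{J'}$. Its homology is the kernel of that multiplication. Hence $y\mapsto y\otimes x-x_{n-1}y\otimes1$ is a quasi-isomorphism $\cK'\to\cK$, and the claim follows by induction.

If $|J|\leq2$, adding a letter in a column already used by $J$ splits a circle, and adding any other letter merges two circles. So iterated comultiplication, from each component of the graph to the circles belonging to it, defines injections $\cK^i\to C^i(\beta)$ for $i\leq3$. They commute with the differentials by the Frobenius relations. Consequently a cycle in $C^2(\beta)$ is a boundary whenever it lies in the image of $\cK^2$. In quantum degree $\slk+3$ that image is everything, which proves (1). In quantum degree $\slk+5$ it is the common kernel of the $\lambda_{cc'}$. Each $\lambda_{cc'}$ vanishes on boundaries because $\Delta(1)$ is symmetric. This proves (2).

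For (3), let $z$ be a cycle. Three letters $c_1<c_2<c_3$ in one column give the equations
\[b^{\rm out}_{23}-b^{\rm in}_{13}+b^{\rm in}_{12}=0,\qquad b^{\rm in}_{23}-b^{\rm in}_{13}+b^{\rm out}_{12}=0,\qquad b^{\rm out}_{23}-b^{\rm out}_{13}+b^{\rm out}_{12}=0.\]
Hence $\lambda_{12}=\lambda_{13}=\lambda_{23}$, and $\lambda_{cc'}(z)$ depends only on the column. For each $i\leq n-2$ there are letters $c<f<c'<f'$ with $c,c'$ in column $i$ and $f,f'$ in column $i+1$. Let $Z$ be the circle formed by strand $i+2$. The triples $\{c,f,c'\}$ and $\{c,c',f'\}$ give
\[a_{fc'}-b^{\rm in}_{cc'}-b_{cc'}(Z)+a_{cf}=0,\qquad a_{c'f'}-a_{cf'}+b^{\rm out}_{cc'}+b_{cc'}(Z)=0.\]
Adding them yields $\lambda_{cc'}=a_{cf}+a_{fc'}+a_{c'f'}-a_{cf'}$. The triples $\{f,c',f'\}$ and $\{c,f,f'\}$ give the same expression for $\lambda_{ff'}$. So all the $\lambda_{cc'}(z)$ equal a single integer $\lambda$. By (2), $z$ is homologous to $\lambda\varphi(\beta)$, and $\varphi(\beta)$ has infinite order.
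\end{proof}

Here is the detailed form of the main theorem. Parts (1) and (2) hold for links as well as knots.

\begin{theorem}\label{thm:main}
Let $\beta$ be a based word. The class $\varphi(\beta)\in\Kh^{2,\slk+5}(\beta)$ satisfies the following.
\begin{enumerate}
\item The isomorphism induced by a Markov move from $\beta$ to $\beta'$ sends $\varphi(\beta)$ to $\pm\varphi(\beta')$. In particular, if $T=\widehat\beta$ is a knot, the isomorphism class of the pair $(\Kh(T),\varphi(T))$ depends only on the transverse isotopy class of $T$.
\item The maps $\pi_c$ and $\iota_c$ preserve $\varphi$. If $\varphi(\beta)$ is nonzero, or has infinite order, then the same holds after a quasipositive braid is inserted anywhere in $\beta$.
\item If $\beta$ contains $\s_i^{-1}$ but not $\s_i$ for some $i$, then $\varphi(\beta)=0$. In particular, $\varphi(T)=0$ if the knot $T$ is a stabilization or has a braid representative that is not right-veering.
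\end{enumerate}
\end{theorem}

\begin{proof}
(1) Consider (M1) first, and let $c_+,c_-$ be the two letters being cancelled. The Reidemeister II map $\rho$ of \cite{BN} is $\pm\mathrm{id}$ on the generators in which both are resolved by $I$. It vanishes on those in which exactly one is resolved by $E$. Thus $\rho\circ\iota_{c_-}=\pm\pi_{c_+}$, and the claim follows from \eqref{eq:natural}.

The other moves involve only positive letters. Let $n$ be the smaller of the braid indices of $\beta$ and $\beta'$, say that of $\beta$. If $n=1$, both classes are zero. Otherwise, delete all negative letters from both words, and insert $(\s_1\cdots\s_{n-1})^2$ in both at the same place, away from the letters involved in the move. This gives positive words $\gamma,\gamma'$ related by the same move, and a square
\[\begin{array}{ccc}
\Kh^{2,\slk(\gamma)+5}(\gamma)&\xrightarrow{\ \cong\ }&\Kh^{2,\slk(\gamma')+5}(\gamma')\\
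\downarrow&&\downarrow\\
\Kh^{2,\slk(\beta)+5}(\beta)&\xrightarrow{\ \cong\ }&\Kh^{2,\slk(\beta')+5}(\beta')
\end{array}\]
that commutes up to sign. The vertical maps are composites of maps $\pi_c$ and $\iota_c$, so they preserve $\varphi$. By Proposition \ref{prop:positive}, the upper left group is infinite cyclic and generated by $\varphi(\gamma)$. The upper right group is then infinite cyclic too. It is generated by $\varphi(\gamma')$, because some homomorphism $\lambda_{cc'}$ takes the value $1$ on that class. So the upper map preserves $\varphi$ up to sign, and hence so does the lower one.

(2) The first statement is \eqref{eq:natural}. An inserted conjugate of $\s_i$ can be removed by one map $\pi_c$ followed by moves (M1), which gives the second.

(3) By (2), we may assume that $\beta$ has a single negative letter, which is alone in its column, and a positive letter in every other column. The negative crossing is nugatory. Changing it gives a positive word $\gamma$ for the same based link, with $\slk(\gamma)=\slk(\beta)+2$. So $\varphi(\beta)$ lies in a group isomorphic to $\Kh^{2,\slk(\gamma)+3}(\gamma)$, which is zero by Proposition \ref{prop:positive}. A stabilization is represented by a word of the stated kind. So is a conjugate of any braid that is not right-veering (\cite[Prop.~3.1]{BG}; see the proof of \cite[Cor.~16]{HS}).
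\end{proof}

\section{Behavior under negative flypes and applications}\label{sec:flype}

Let $\omega$ be a word in $\Braid_n$, with $n\geq2$. The words
\[\beta_+:=\s_n^{-1}\s_{n-1}\s_n^2\,\omega\qquad\text{and}\qquad\beta_-:=\s_n^2\s_{n-1}\s_n^{-1}\,\omega\]
in $\Braid_{n+1}$ are related by a negative flype. In all three words, let $p$ be the point of the cut on strand $n$, and let $v$ be the point of the cut on strand $n-1$.

Put $C:=C(\omega)$ and $X:=x_v$. Let $C_E$ be the reduced complex of the closure of the tangle $E_{n-1}\omega$, with signs determined by the letters of $\omega$ alone. There are saddle maps $S$ between $C$ and $C_E$ in both directions. By \eqref{eq:saddle} we have $SX=0$ and $SS=X$ on $C$. Define a complex
\[R:=\big(C\xrightarrow{X}C\xrightarrow{X}C\xrightarrow{S}C_E\big),\]
with the four summands shifted up in homological degree by $0,1,2,3$, and with differential
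\[D(z_0,z_1,z_2,z_3)=(dz_0,\ Xz_0-dz_1,\ Xz_1+dz_2,\ Sz_2-dz_3).\]

\begin{proposition}\label{prop:flype}
There are isomorphisms $\Kh(\beta_\pm)\cong H(R)$ under which
\[\varphi(\beta_+)=(\varphi(\omega),0,0,0),\qquad\varphi(\beta_-)=(\varphi(\omega),0,2\psi(\omega),0).\]
\end{proposition}

\begin{proof}
Replace the block $\s_n^2$ by the subcomplex of Lemma \ref{lem:twist}, which contains $\varphi(\beta_\pm)$. Record a state of the first four letters by three digits: the number of $E$'s in $\s_n^{-1}$, in $\s_{n-1}$, and in $\s_n^2$. We use this order of digits for both words. After strand $n+1$ is closed up, the states are the following tangles on strands $n-1$ and $n$:
\[\begin{array}{c|c}
I\sqcup\bigcirc & 000,\ 101,\ 102\\
E\sqcup\bigcirc & 010\\
I & 001,\ 002,\ 100,\ 111,\ 112\\
E & 011,\ 012,\ 110
\end{array}\]
A subscript will give the label of the extra circle. This splits the complex into sixteen summands, each a copy of $C$ or $C_E$. We write $\st{001}z$ for the element $z$ of the summand $\st{001}$, and so on.

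The next table lists the part of the differential that comes from the first four letters, on nine of the summands. It is read off from Lemma \ref{lem:twist} and the sign rule, using $x_p=0$. Here $Y$ is multiplication by $x$ on the top arc of $E$.
\[\begin{array}{c|c|c}
&\beta_+&\beta_-\\ \hline
\st{000}_1&\st{001}+\st{010}_1S&\st{001}+\st{010}_1S\\
\st{010}_1&-\st{011}&\st{011}\\
\st{100}&-\st{101}_x-\st{110}S+\st{000}_x&\st{101}_x+\st{110}S+\st{000}_x\\
\st{101}_1&-\st{111}+\st{001}-\st{102}_x&-\st{111}-\st{001}-\st{102}_x\\
\st{110}&\st{010}_x+\st{111}S&-\st{010}_x-\st{010}_1Y+\st{111}S\\
\st{102}_1&-\st{112}+\st{002}&\st{112}+\st{002}\\ \hline
\st{000}_x&\st{010}_xS&\st{010}_xS\\
\st{102}_x&-\st{112}X&\st{112}X\\
\st{002}&\st{012}S&\st{012}S
\end{array}\]
The first six summands map to the summands listed first in their rows by a triangular matrix with diagonal entries $\pm\mathrm{id}$. So they generate an acyclic subcomplex. In the quotient these six summands vanish, and for $\beta_\pm$ we have
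\[\st{001}=\st{011}=0,\quad\st{111}=-\st{102}_x,\quad\st{010}_x=\pm\st{102}_xS,\quad\st{112}=\pm\st{002}.\]
By the last three rows, the quotient is $R$, with summands
\[\st{000}_x,\qquad\pm\st{102}_x,\qquad\mp\st{002},\qquad\mp\st{012}.\]

Apart from terms in $\st{001}$ and $\st{011}$, the cycle $\varphi(\beta_\pm)$ equals
\[\st{000}_x\,\varphi(\omega)+\st{010}_x\,\eta+\st{002}\,\psi(\omega).\]
Here $\eta\in C_E$ is the sum of the terms pairing the displayed letter $\s_{n-1}$ with a positive letter of $\omega$ in column $n-1$ or $n-2$. The image of this cycle in $R$ is $(\varphi(\omega),S\eta,\mp\psi(\omega),0)$.

Let $u\in C$ be the all-$I$ resolution with label $1$ on strand $n-1$ and $x$ elsewhere. Both $du$ and $S\eta$ are the sum, over the positive letters $f$ in columns $n-1$ and $n-2$, of the all-$x$ generator in which only $f$ is resolved by $E$. Also $Xu=\psi(\omega)$. Adding the boundary
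\[D(0,u,0,0)=(0,-S\eta,\psi(\omega),0)\]
gives the two formulas.
\end{proof}

To use Proposition \ref{prop:flype}, we must decide when $(0,0,\psi(\omega),0)$ is a boundary. The last two summands of $R$ form a subcomplex $R'$. It is a copy of $C(\s_{n-1}\omega)$, shifted up in degree by two, in which $(\psi(\omega),0)$ is the cycle $\psi(\s_{n-1}\omega)$.

\begin{lemma}\label{lem:kernel}
Work over $\Q$, and suppose $H^1(C)=0$. Then the kernel of $\Kh^0(\s_{n-1}\omega)\to H^2(R)$ is the image of $H^0(C)$ under $z\mapsto(Xz,0)$.
\end{lemma}

\begin{proof}
The quotient $R/R'$ is the cone of $X:C\to C$. Since $H^1(C)=0$, every class in $H^1(R/R')$ is represented by $(0,z)$ for a cycle $z\in C^0$. The connecting homomorphism sends this class to $(Xz,0)$.
\end{proof}

\begin{theorem}\label{thm:flype}
Let $n,k\geq 2$. Let $P,Q\in\Braid_n$ each have the form $\gamma\s_{n-1}\gamma'$ with $\gamma,\gamma'$ quasipositive (possibly trivial), and set
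\[\beta=\s_n^{-1}P\s_n^{k}Q,\qquad\beta'=\s_n^{k}P\s_n^{-1}Q,\]
based on strand $n$. The isomorphism induced by the flype does not send $\varphi(\beta)$ to $\pm\varphi(\beta')$. If $\widehat\beta$ is a rigid knot, then $\widehat\beta$ and $\widehat\beta'$ are not transversely isotopic.
\end{theorem}

\begin{proof}
First let $P=Q=\s_{n-1}$ and $k=2$. This is the situation of Proposition \ref{prop:flype} with $\omega=\s_{n-1}$. Since $\varphi(\omega)=0$, we have $\varphi(\beta_+)=0$. The closure of $\omega$ is an unlink, so $H^1(C)=0$, and $\psi(\omega)$ is nonzero in $H^0(C;\Q)$. The map $X$ is zero on $H(C)$, because $v$ and $p$ lie on the same component. The projection $R'\to C$ therefore kills the kernel in Lemma \ref{lem:kernel}, but does not kill $(\psi(\omega),0)$. Hence $\varphi(\beta_-)\neq0$.

In general, the flype is an isotopy supported in the tangle formed by column $n$ and strand $n+1$. It fixes $P$, $Q$ and $p$, and turns over the box $\s_n^k$. So it commutes, up to isotopy, with the band moves that remove the quasipositive factors of $P$ and $Q$ and $k-2$ letters of $\s_n^k$. By Theorem \ref{thm:main}, these band moves send $\varphi(\beta)$ to $\pm\varphi(\beta_+)=0$, and $\varphi(\beta')$ to $\pm\varphi(\beta_-)\neq0$. This proves the first statement.

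Suppose that the knot is rigid and that the two closures are transversely isotopic. Follow the flype by a sequence of Markov moves from $\beta'$ back to $\beta$. By Lemma \ref{lem:rigid} and Theorem \ref{thm:main}, the composite fixes $\varphi(\beta)$ up to sign. Then the flype sends $\varphi(\beta)$ to $\pm\varphi(\beta')$, a contradiction.
\end{proof}

\begin{remark}
The two classes in Proposition \ref{prop:flype} differ by twice a class. So this flype is invisible to $\varphi$ with $\Z/2\Z$ coefficients.
\end{remark}

\section{Examples}\label{sec:examples}

\begin{theorem}\label{thm:effective}
For every $a\geq 0$, the class $\varphi(\widehat{A}_a)$ is zero and the class $\varphi(\widehat{B}_a)$ has infinite order. In particular, $\varphi$ is an effective transverse invariant, and so is the property that $\varphi$ vanishes.
\end{theorem}

The rest of this section is the proof. Set $k=2a+1$ and
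\[\omega:=\s_1^2\cdot\s_2\cdot\s_1^{-1}\cdot\s_2^k\cdot\s_1^{-2}\in\Braid_3.\]
Two applications of $\s_1\s_2^m\s_1^{-1}=\s_2^{-1}\s_1^m\s_2$ give $\omega=\s_1\s_2^{-2}\s_1^{k+1}\s_2\s_1^{-1}$. Conjugation by the half twist in $\Braid_4$ exchanges $\s_1$ and $\s_3$. So $A_a$ is conjugate to $\beta_+$, and $B_a$ is conjugate to $\beta_-$. By Proposition \ref{prop:flype}, we can compute in $R$.

\subsection{Notation}
Replace each of the five blocks of $\omega$ by its model from Lemma \ref{lem:twist}. This is compatible with $X$ and $S$. A cycle that bounds in the resulting complex also bounds in $R$, and for $k=1$ the resulting complex is quasi-isomorphic to $R$.

A resolution is a string of five digits, where the digit $m$ stands for $E^{(m)}$ in the corresponding block and $0$ stands for $I$. To find its circles, read the blocks with nonzero digit as a cyclic word in $E_1$ and $E_2$. If this word is nonempty, there is one circle between any two cyclically consecutive equal letters (a single letter is consecutive to itself), and exactly one other circle.

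Besides $v$, we use the point $\ell$ of the cut on strand $1$, and the points $r_1,\dots,r_4$ on strand $2$ just above blocks $1,\dots,4$. The symbol $\g{11102}$ denotes the generator of $C$ with all labels $x$. A subscript, as in $\g{11102}_v$, means that the circle through that point is labeled $1$ instead. A superscript $E$ denotes a generator of $C_E$.

The differential $d$ raises the first, second or fourth digit, or lowers the third or fifth. Its sign is $-1$ to the sum of the preceding digits. It acts by a saddle between the digits $0$ and $1$. Between the digits $1$ and $2$ it acts in $C$ by
\[x_v-x_{r_1}\ \text{ in block 1},\qquad x_{r_3}-x_{r_4}\ \text{ in block 4},\qquad x_{r_4}-x_v\ \text{ in block 5}.\]
In the formulas below, every term that is not displayed vanishes because it multiplies two labels $x$. When $k=1$, symbols with fourth digit $2$ are zero. We have
\[\psi(\omega)=\g{00000},\qquad\varphi(\omega)=\g{20000}+\g{01010}_{r_2}+\g{00020}.\]

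\subsection{The class of $A_a$ vanishes}
Put
\[s^{ef}:=\g{e100f}-\g{e111f}+\g{e012f}.\]
For $e,f\geq1$, let $s^{ef}_v$ be the same sum with subscript $v$ on each term. The three middle blocks contribute nothing to $ds^{ef}_v$. Indeed, $\g{e100f}_v$ and $\g{e111f}_v$ both map to $(-1)^{e+1}\g{e101f}_v$ under these blocks, and $\g{e012f}_v$ maps to zero. The outer blocks give
\[ds^{11}_v=s^{21}+s^{10},\qquad ds^{22}_v=s^{21},\qquad ds^{12}_v=s^{22}-s^{11}.\]
We also have
\begin{align}
d\g{20001}_v&=\g{20000},\notag\\
d\g{01000}_\ell&=\g{11000}-\g{01010}_\ell,\notag\\
d\g{01110}_\ell&=\g{11110}-\g{01010}_\ell-\g{01010}_{r_2}+\g{01120},\notag\\
d\g{00120}&=\g{10120}+\g{01120}+\g{00020},\notag\\
d\g{20002}_v&=-\g{20001},\label{eq:a}\\
d\g{20102}_{r_1}&=\g{21102}+\g{20002},\label{eq:b}\\
d\g{11102}_v&=\g{21102}+\g{11101},\label{eq:c}\\
d\g{11102}_{r_4}&=\g{11002}-\g{11112}-\g{11101},\notag\\
d\g{00122}&=\g{10122},\notag\\
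d\g{01102}^E_{r_1}&=\g{11102}^E=S\g{11102}_v.\label{eq:d}
\end{align}
In \eqref{eq:d}, the circle through $r_1$ lies between the extra $E_2$ and block $2$. It does not contain $p$, so it may be labeled $1$. Now define
\begin{align*}
z_0&:=\g{20001}_v+\g{01000}_\ell-\g{01110}_\ell+\g{00120}-s^{11}_v+s^{22}_v,\\
z_1&:=s^{12}_v-\g{20002}_v,\\
z_2&:=\g{20102}_{r_1}-\g{11102}_v-\g{11102}_{r_4}-\g{00122},\\
z_3&:=-\g{01102}^E_{r_1}.
\end{align*}
On $z_0$ and $z_1$, the map $X$ erases a subscript $v$ and kills every other term. The map $S$ kills every term of $z_2$ except $\g{11102}_v$. The formulas above give
\begin{align*}
dz_0&=\varphi(\omega),\\
dz_1&=\g{20001}-s^{11}+s^{22}=Xz_0,\\
dz_2&=\g{20002}-s^{12}=-Xz_1,\\
dz_3&=-\g{11102}^E=Sz_2.
\end{align*}
Hence $D(z_0,z_1,z_2,z_3)=(\varphi(\omega),0,0,0)$. By Proposition \ref{prop:flype},
\[\varphi(\widehat A_a)=0\qquad\text{and}\qquad\varphi(\widehat B_a)=2\,(0,0,\psi(\omega),0).\]

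\subsection{The class of $B_a$ has infinite order}
By part (2) of Theorem \ref{thm:main}, it suffices to treat $k=1$. We work over $\Q$. Write $\psi$ and $\mu$ for the cycles $(\psi(\omega),0)$ and $(\g{11101},0)$ of $R'$. We must show that $\psi$ is nonzero in $H(R)$.

\begin{lemma}\label{lem:independent}
The classes $\psi$ and $\mu$ are linearly independent in $H(R')$.
\end{lemma}

\begin{proof}
Deleting the second $\s_2$ from $\s_2\omega$ leaves $\s_2\s_1\s_2\s_1^{-2}=\s_1\s_2\s_1^{-1}$. So $\s_2\omega$ is quasipositive, and $\psi\neq0$ by \cite[Thm.~4 and Cor.~1]{Plam}.

Divide $R'$ by the subcomplex in which the last digit is $0$. This kills $\psi$, so it suffices to show that $\mu$ survives. Up to signs, the quotient is the cone of $x_{r_4}-x_v:U\to U$, where $U$ is the reduced complex of the closure of $\s_2\s_1^2\s_2\s_1^{-1}\s_2E_1$. This closure is a knot, so $x_{r_4}-x_v$ is zero on $H(U)$. The cycle $\mu$ lies in the target copy of $U$, where the last digit is $1$. It remains to show that $\mu\neq0$ in $H(U)$.

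Let $\theta$ be the functional on $U$ that takes the value $1$ on $\g{11101}$ and $\g{10101}^E$, the value $-1$ on $\g{20101}$ and $\g{01101}^E$, and $0$ on all other generators. Exactly four generators of $U$ have a boundary involving these. The relevant terms are
\begin{align*}
\g{10101}_v&\mapsto\g{20101}+\g{10101}^E,&\g{10101}_{r_1}&\mapsto-\g{20101}-\g{11101},\\
\g{01101}&\mapsto\g{11101}+\g{01101}^E,&\g{00101}^E&\mapsto-\g{10101}^E-\g{01101}^E.
\end{align*}
So $\theta$ vanishes on boundaries, while $\theta(\mu)=1$.
\end{proof}

The closure of $\omega$ is the positive Hopf link. Thus $H^1(C)=0$ and $H^0(C)\cong\Q$. By Lemma \ref{lem:kernel}, the kernel of $H(R')\to H(R)$ in the homological degree of $\psi$ has dimension at most one. We now find a nonzero element of this kernel. We have
\begin{gather*}
d\g{00000}_\ell=\g{10000},\qquad d\g{10001}_v=\g{20001}-\g{10000},\\
d\g{00001}=\g{10001}+\g{00000},\qquad S\g{00001}=0.
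\end{gather*}
By the first line and \eqref{eq:a}, the chain
\[\zeta:=\g{00000}_\ell+\g{10001}_v+\g{20002}_v\]
is a cycle in $C^0$, and $X\zeta=\g{10001}+\g{20002}$. By the second line, $\g{10001}$ is homologous to $-\psi$ in $R'$. By \eqref{eq:b}, \eqref{eq:c} and \eqref{eq:d}, the chain $(\g{20102}_{r_1}-\g{11102}_v,\ z_3)$ of $R'$ has boundary $\g{20002}-\mu$.

The kernel therefore contains $\mu-\psi$. By Lemma \ref{lem:independent}, it is spanned by this class and does not contain $\psi$. This completes the proof of Theorem \ref{thm:effective}. \qed

\begin{remark}
Hubbard-Saltz computed $\kappa(B_0)=2$ \cite{HS}. So $\psi(\widehat B_0)=0$ in their setting, and the right-veering criterion of \cite{GLW}, whose hypothesis forces $\kappa>2$, does not apply to $B_0$. Theorems \ref{thm:main} and \ref{thm:effective} show nonetheless that every braid representing the transverse knot $\widehat B_0$ is right-veering.
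\end{remark}

\end{document}
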